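# Gröbner bases of arbitrary zero-dimensional ideals in matrix multiplication time

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $I$ be a zero-dimensional ideal generated by polynomials of degree at most $d$ in $n$ variables over a field. Nothing is assumed about its multiplicities, the coordinates, or the zeros at infinity. In a first part, a randomized algorithm computes the reduced Gröbner basis of $I$, for any monomial order, in $(nd)^{O(1)}d^{\omega n}$ field operations, where $\omega$ is the exponent of matrix multiplication. In a second part $n$ is fixed, and the cost drops to $\tilde O(d^{\omega(n-1)+1})$ for graded orders and $\tilde O(d^{\omega(n-1)+2})$ for the lexicographic order. No exponent below $\omega(n-1)$ is possible. Both algorithms deform the system with a parameter $t$. They rest on a theorem of Briançon–Skoda type: however degenerate the system is, the torsion created by a random deformation is killed by $t^n$.

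## 1. Introduction

### 1.1 Context and results

The solutions of a polynomial system can be represented by triangular sets or by univariate parametrizations. These representations usually forget the ideal, and keep at best a multiplicity for each point. Dahan [8] asks for efficient methods that preserve the ideal. He gives one for ideals $\langle a,b,T(x)\rangle$ in two variables, and leaves open its complexity and the case of more variables.

This article treats the problem behind these questions: the worst-case cost of a Gröbner basis of a zero-dimensional ideal, radical or not, in any number of variables. The natural target is the cost of linear algebra in dimension $d^n$, the Bézout number. The obstacle lies at infinity, as a classical example of Masser and Philippon shows (see [5]).

**Example 1.** Take
$$f_1=x_1^d,\qquad f_i=x_{i-1}-x_i^d\quad(1<i<n),\qquad f_n=1-x_{n-1}x_n^{d-1}.$$
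The Gröbner basis is $\{1\}$. Restrict an identity $1=\sum q_if_i$ to the curve $f_2=\dots=f_n=0$, parametrized by $x_n=1/u$. There $f_1=u^{(d-1)d^{n-1}}$, so $\deg q_1\ge(d-1)d^{n-1}$. Macaulay matrices of smaller degree do not reveal the basis. ∎

In this example the zero at infinity is isolated, and a projective change of coordinates helps. It no longer does when the zeros at infinity form a curve or a larger variety. One can then deform the system with a parameter $t$, but earlier algorithms carry $t$ to a precision comparable to $d^n$. We show that degree $nd+1$ and a precision polynomial in $n$ and $\log d$ always determine the ideal.

**Main results.** The input consists of polynomials $f_1,\dots,f_s\in k[x_1,\dots,x_n]$ of degree at most $d$, with $n,d\ge2$. The ideal $I$ that they generate is assumed to be zero-dimensional or the unit ideal. The algorithms draw random elements from a finite set $S\subset k$, and fail with probability at most $d^{O(n)}/|S|$.

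**Theorem 1.** *For any monomial order, the reduced Gröbner basis of $I$ can be computed in*
$$(nd)^{O(1)}\,(s+d^n)\,d^{(\omega-1)n}$$
*operations in $k$.*

Linearly independent input polynomials number at most $d^n+n$, and the bound is then $(nd)^{O(1)}d^{\omega n}$. For quadratic systems it reads $n^{O(1)}2^{\omega n}$.

**Theorem 2.** *Fix $n$, and let $s=O(d^{n-1})$. The reduced Gröbner basis of $I$ can be computed in*

1. *$\tilde O(d^{\omega(n-1)+1})$ operations for any graded order;*
2. *$\tilde O(d^{\omega(n-1)+1})$ operations for the lexicographic order, if $n=2$ or if $I\cap k[x_1]$ is generated by a separable polynomial;*
3. *$\tilde O(d^{\omega(n-1)+2})$ operations for the lexicographic order in all cases;*
4. *$\tilde O(d^{\omega n})$ operations for any order.*

*Each further batch of $d^{n-1}$ input polynomials adds $\tilde O(d^{\omega(n-1)+1})$ operations.*

These bounds are close to optimal. Under the hypotheses of Theorem 2, a Gröbner basis for any order is at least as hard as a product of matrices of size $\Theta(d^{n-1})$ (Proposition 4).

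**Motivation.** The bound $d^{\omega(n-1)+1}$ is what Macaulay matrices cost for a *homogeneous* zero-dimensional ideal, where $O(d)$ matrices of size $O(d^{n-1})$ are reduced. For graded orders, an arbitrary affine system thus meets the same bound. Primary decomposition, another aim of [8], follows within the cost of Theorem 1 and one univariate factorization (Corollary 1).

### 1.2 Previous and related work

**Under regularity assumptions.** When the homogenized system has finitely many zeros, Lazard's method [21] works with matrices of size about $\binom{nd+1}{n}$. This costs about $d^{\omega n}$ for fixed $n$, and about $4^{\omega n}$ for $d=2$. Finer analyses such as [1] require regular sequences in suitable position. The change of order [11] has been accelerated in [10, 3, 27]. These works make stability or genericity assumptions, unless the multiplication matrices are given.

**Without assumptions.** Lakshman [20] proved the bound $d^{O(n)}$, and Hashemi and Lazard [15] sharpened it in terms of the mean degree. Mourrain [26] recovers the quotient algebra of a square system from Bezoutian matrices. As far as we know, all earlier bounds valid for every zero-dimensional ideal have larger exponents than those above.

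The Kronecker solver [13, 16] is essentially quadratic in $d^n$, but it does not preserve the ideal. In two variables, Hermite forms of Sylvester matrices go back to Lazard [22]. Recent work includes [29, 30, 2].

**About the tools.** Deforming a system is classical [6, 20]. Theorem 3 below belongs to the family of the Briançon–Skoda theorem [4, 23]. Koszul complexes on a normalized blow-up were used by Ein and Lazarsfeld [9] for the effective Nullstellensatz. Comparing complexes on a blow-up and concluding by a derived splitting is the method of [24], and the splitting appears in [18]. Building a quotient one degree at a time is dual to Mourrain's integration method [25]. The doubling steps follow Keller-Gehrig [17]. What is new here is the bound on the torsion of a deformed system and its use to compute Gröbner bases.

### 1.3 Organization

Section 2 gathers the linear algebra. Section 3 bounds the torsion, and Section 4 uses this bound to discard the zeros at infinity. Theorem 1 is proved in Section 5 and Theorem 2 in Section 6. Section 7 gives the lower bound.

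**Notations and conventions.**

- $\omega>2$ is such that $r\times r$ matrices can be multiplied in $O(r^\omega)$ operations. The notation $\tilde O$ hides logarithmic factors.
- $k[x]=k[x_1,\dots,x_n]$ and $A=k[x]/I$. The lexicographic order has $x_1\prec\dots\prec x_n$.
- A monomial is *standard* if it is not the leading monomial of an element of $I$.
- $\rho=nd$ and $\Delta=nd^n$.
- *Torsion* means torsion with respect to powers of $t$. We write $\bar Q$ for a module $Q$ modulo its torsion, and $Q/t^M$ for $Q/t^MQ$.
- If $k$ is too small, we work in an extension of degree $O(n\log d)$. This changes neither the reduced basis nor the bounds.
- An algorithm stops and reports failure if it exceeds its time bound.

## 2. Preliminaries

### 2.1 Linear algebra in finite modules

Let $\Gamma$ be $k$ or $k[x_1]$. If $\Gamma=k$, a *module of size $r$* is a vector space of dimension at most $r$.

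If $\Gamma=k[x_1]$, it is a module with at most $r$ generators and dimension at most $rd$ over $k$. It is given by the Hermite basis $H$ of its relations, written as rows. Thus $H$ is lower triangular with monic diagonal, and each diagonal entry has larger degree than the rest of its column. The column degrees of $H$ add up to the dimension of the module. Elements are stored reduced modulo $H$, and a homomorphism is given by the images of the generators.

We use the following results.

**Fact 1** ([19, 28]). *The Hermite form of a nonsingular $r\times r$ matrix over $k[x_1]$ whose column degrees add up to $O(rd)$ can be computed in $\tilde O(r^\omega d)$ operations. So can its shifted Popov form, for any shift.*

**Fact 2** ([27]). *Given $n$ commuting $D\times D$ matrices over $k$ and a vector $v$, the reduced Gröbner basis of the annihilator of $v$ in $k[x]$ can be computed, for any order, in $\tilde O(nD^\omega)$ operations.*

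**Lemma 1.** *For modules of size $O(r)$ and lists of $O(r)$ elements, each task below costs $O(r^\omega)$ if $\Gamma=k$, and $\tilde O(r^\omega d)$ if $\Gamma=k[x_1]$.*

- *(a) Reduce a list of vectors whose column degrees add up to $O(rd)$.*
- *(b) For a list $V$, compute the Hermite basis of its relations and the quotient by the submodule $\langle V\rangle$. Compute also generators of $\langle V\rangle$, no more numerous than those of the ambient module.*
- *(c) Write a list of elements of $\langle V\rangle$ as combinations of $V$, with coefficients reduced modulo the relations of $V$.*
- *(d) Apply a homomorphism to a list.*

*Proof.* The case $\Gamma=k$ is standard. Otherwise apply Fact 1 to
$$\begin{pmatrix}H&0\\-V&1\end{pmatrix},\qquad \begin{pmatrix}0&H\\1&V\end{pmatrix},\qquad \begin{pmatrix}H&0&0\\-V&1&0\\0&-W&1\end{pmatrix}.$$
The first Hermite form contains $-V$ reduced modulo $H$, which gives (a). The diagonal blocks of the second are the Hermite bases of the relations of $V$ and of $\langle H,V\rangle$, which gives (b). For (c), compute the relations of the list $V$ followed by the given elements: the last rows have diagonal entry $1$. The third form contains $-WV$ reduced modulo $H$, which gives (d). ∎

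These tasks are called *basic operations*.

### 2.2 Quotients and torsion

**Lemma 2.** *Let $B$ be a quotient algebra of $k[x]$, given as a $\Gamma$-module of size $r$ with its operators of multiplication by the variables. Given $s$ elements of $B$, the quotient by the ideal they generate can be computed, with its operators, in $O(s/r+n\log(rd))$ basic operations.*

*Proof.* Compute the $\Gamma$-submodule $N$ spanned by the elements, taking $r$ of them at a time. For each variable $x_i$ in turn and for $b=0,1,\dots,\lceil\log_2(rd)\rceil$, replace $N$ by $N+x_i^{2^b}N$. The powers of $x_i$ are obtained by squaring, and (b) keeps the number of generators at most $r$. By Cayley–Hamilton the final $N$ is the ideal. ∎

**Lemma 3.** *If $t^n$ kills the torsion of a $\Gamma[t]$-module $Q$, then multiplication by $t^n$ identifies $\bar Q/t^M$ with the submodule $t^n(Q/t^{M+n})$.*

*Proof.* Multiplication by $t^n$ induces an isomorphism $\bar Q\to t^nQ$. ∎

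## 3. A deformation with bounded torsion

### 3.1 The random deformation

Two settings are treated together. For $e=0$ let $\Gamma=k$, and for $e=1$ let $\Gamma=k[x_1]$. The *projective variables* are $x_0,x_{e+1},\dots,x_n$. Let $P_j$ be the $\Gamma$-module of forms of degree $j$ in them, and let $f_j^h\in P_d$ be the homogenization of $f_j$. Set
$$(X_0,\mathcal L)=(\mathbb P^n,\mathcal O(d))\ \text{ if }e=0,\qquad (X_0,\mathcal L)=(\mathbb P^{n-1}\times\mathbb P^1,\mathcal O(d,d))\ \text{ if }e=1.$$
The $f_j^h$ are sections of $\mathcal L$, and the self-intersection number of $\mathcal L$ is at most $\Delta$.

Choose at random scalars $c_{ij}$ and the coefficients of sections $g_i$ of $\mathcal L$. Put
$$F_i=\sum_jc_{ij}f_j^h+t\,g_i\quad(1\le i\le n),\qquad R_j=P_j[t]\big/\langle F_1,\dots,F_n\rangle_j .$$
Let $J\subset I$ be the ideal of $k[x]$ generated by the $F_i$ at $t=0$, $x_0=1$.

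Let $X=X_0\times\mathbb A^1$, with coordinate $t$ on $\mathbb A^1$. Consider the rational map $X\dashrightarrow\mathbb P^N$ whose coordinates are the $f_j^h$ and the $t\mu$, where $\mu$ runs over the monomial sections of $\mathcal L$. It is defined wherever $t\ne0$. Let $Y_0\subset X\times\mathbb P^N$ be the closure of its graph. Each $F_i$ corresponds to a linear form $F_i'$ on $\mathbb P^N$. The only condition needed on the deformation is:

> **(G)** $F_1',\dots,F_n'$ have finitely many common zeros on $Y_0\cap\{t=0\}$.

**Lemma 4.** *Condition (G) fails with probability at most $n^2(d+1)^n/|S|$. If it holds, $J$ is zero-dimensional or the unit ideal.*

*Proof.* The variety $Y_0$ is flat over $\mathbb A^1$, and its fibres over $t\neq0$ are copies of $X_0$. So its fibre over $0$ has pure dimension $n$, and degree at most $n(d+1)^n$ in the Segre embedding of $X_0\times\mathbb P^N$.

Cutting properly by a hyperplane of $\mathbb P^N$ does not increase this degree. At each of the $n$ steps there are therefore at most $n(d+1)^n$ components. The next form vanishes on a given component with probability at most $1/|S|$. This proves the bound.

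Over the affine points outside $V(I)$, the map $Y_0\to X$ is an isomorphism. Hence (G) implies that $V(J)\setminus V(I)$ is finite. ∎

From now on assume (G). Since $Y_0$ is proper over $\mathbb A^1$, the zero locus of the $F_i'$ is finite over an open neighbourhood $U$ of $0$. We replace $\mathbb A^1$ by $U$ and localize the $R_j$ accordingly. This affects neither their torsion nor their quotients by powers of $t$.

Let $X^\circ=\mathbb P^{n-e}\times\operatorname{Spec}\Gamma\times U$, an open subset of $X$. Let $Z$ be the closure in $X^\circ$ of $V(F)\cap\{t\ne0\}$. It is finite over $\operatorname{Spec}\Gamma\times U$ and flat over $U$. Its fibre $Z_0$ over $t=0$ is finite, of length at most $\Delta$.

### 3.2 Bounding the torsion

**Theorem 3.** *Assume (G).*

- *(A) If $j\ge\rho-1$, or if $e=0$ and $j$ is arbitrary, then $t^n$ kills the torsion of $R_j$.*
- *(B) If $j\ge\rho-1$, then $\bar R_j$ embeds in $H^0(Z,\mathcal O(j))$, and its image contains $t^nH^0(Z,\mathcal O(j))$.*

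*Proof.* We may assume that $k$ is algebraically closed. Let $K$ be the Koszul complex of $F_1,\dots,F_n$ on $X^\circ$, placed in degrees $-n,\dots,0$.

*Step 1: hypercohomology.* The terms of $K(j)$ are sums of sheaves $\mathcal O(j-ad)$ with $0\le a\le n$. For $j\ge\rho-1$ they have no higher cohomology, so $R_j=\mathbb H^0(K(j))$.

If $e=0$ and $j$ is arbitrary, the only higher cohomology is $H^n$. A differential reaching $R_j$ in the spectral sequence would have to start from the term $a=n+1$, which is zero. So $R_j$ embeds in $\mathbb H^0(K(j))$.

Where $t\ne0$, the locus $V(F)$ has codimension $n$, so $K$ resolves $\mathcal O_Z$ there. This gives the embedding in (B).

*Step 2: two Koszul complexes.* Let $Y$ be the normalization of the part of $Y_0$ above $X^\circ$. The projection $\pi:Y\to X^\circ$ is proper, and is an isomorphism where $t\neq0$.

The base ideal of the rational map contains $t$, and it pulls back to $\mathcal O_Y(-E)$ for an effective Cartier divisor $E$. Let $\varepsilon$ be the canonical section of $\mathcal O_Y(E)$. Then $F_i=\varepsilon F_i'$, and $t=\varepsilon t'$ for a section $t'$ of $\mathcal O_Y(-E)$.

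Let $K'$ be the Koszul complex of $F_1',\dots,F_n'$ on $Y$. Define
$$\alpha:\pi^*K\to K',\qquad \beta:K'\to\pi^*K$$
to be, in degree $-a$, multiplication by $\varepsilon^a$ and by $t^{n-a}t'^a$ respectively. The relations $F_i=\varepsilon F_i'$ and $t=\varepsilon t'$ show that both are maps of complexes, and that $\beta\alpha=t^n$. Where $t\ne0$, $\alpha$ is an isomorphism.

*Step 3: a splitting.* We use Grothendieck duality [14]. Let $\omega_Y^\bullet$ be the dualizing complex of $Y$, and put
$$\mathcal D=\pi^!\mathcal O_{X^\circ}=\omega_Y^\bullet[-n-1]\otimes\pi^*\omega_{X^\circ}^{-1}.$$
This complex lies in degrees $\ge0$, and its cohomology in degree $0$ is $\omega_Y\otimes\pi^*\omega_{X^\circ}^{-1}$. Since $Y$ is normal, the Jacobian determinant of $\pi$ is a section of this sheaf. It defines a map $\gamma:\mathcal O_Y\to\mathcal D$. Composing with the trace gives
$$\mathcal O_{X^\circ}\to R\pi_*\mathcal O_Y\to R\pi_*\mathcal D\to\mathcal O_{X^\circ}.$$
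The composite is the identity where $t\ne0$, hence everywhere.

Put $N_j=\mathbb H^0(Y,K'\otimes\mathcal D(j))$. From $\alpha$ and $\gamma$ on one side, and from $\beta$, the projection formula and the trace on the other, we obtain maps
$$\mathbb H^0(K(j))\xrightarrow{\ p\ }N_j\xrightarrow{\ q\ }\mathbb H^0(K(j)),\qquad qp=t^n. \tag{1}$$
The map $p$ becomes an isomorphism when $t$ is inverted.

*Step 4: $N_j$ has no torsion.* Let $C\subset Y$ be the zero scheme of the $F_i'$. It has dimension at most one, and by (G) it meets $\{t=0\}$ in a finite set. By self-duality of the Koszul complex, $K'\otimes\mathcal D$ is isomorphic to $R\mathcal Hom(K',\omega_Y^\bullet)[-1]$ up to a line bundle.

Let $\mathcal G$ be a coherent sheaf whose support has dimension at most one. Then $R\mathcal Hom(\mathcal G,\omega_Y^\bullet)$ lies in degrees $-1$ and $0$, and its cohomology in degree $-1$ has no associated closed point. The cohomology sheaves of $K'$ are such sheaves, and they lie in degrees $\le0$.

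Hence $K'\otimes\mathcal D$ has no cohomology in negative degrees. Its cohomology $\mathcal H$ in degree $0$ is a twist of $\mathcal Ext^{-1}(\mathcal O_C,\omega_Y^\bullet)$. The associated points of $\mathcal H$ are generic points of curves in $C$, and $t$ vanishes at none of them. So $\mathcal H$ and $N_j=H^0(\mathcal H(j))$ have no torsion.

*Step 5: conclusion.* A torsion element of $R_j$ is killed by $p$. By (1) and Step 1 it is killed by $t^n$. This is (A).

Having no torsion, $\mathcal H$ is a module over the structure sheaf of the closure of $C\setminus\{t=0\}$, and this closure maps to $Z$. Let $z\in H^0(Z,\mathcal O(j))$. Multiply the section of $\mathcal H$ defined by $\gamma$ by the pull-back of $z$. This gives $z'\in N_j$, equal to $p(z)$ where $t\ne0$. By (1), the element $q(z')\in R_j$ equals $t^nz$ where $t\neq0$. This is (B). ∎

### 3.3 The limit algebra

Choose a random linear form $\ell$ in the projective variables. With probability at least $1-\Delta/|S|$ it vanishes at no point of $Z_0$, and we assume this.

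Let $\Lambda$ be the $t$-adic completion of the coordinate ring of $Z$. It is a free $k[[t]]$-module of rank at most $\Delta$, and it contains $u_i=x_i/\ell$ for each projective variable $x_i$. By Hensel's lemma,
$$\Lambda=\Lambda^{\mathrm{aff}}\times\Lambda^\infty,$$
where $u_0$ is invertible in the first factor and nilpotent modulo $t$ in the second.

For $j\ge\rho-1$, the map $b\mapsto b/\ell^j$ embeds the completion of $\bar R_j$ in $\Lambda$. Call its image $L_j$. Then $L_j/t^M=\bar R_j/t^M$ for all $M$. Multiplication by $\ell$ becomes the inclusion $L_j\subset L_{j+1}$, and multiplication by $x_i$ becomes multiplication by $u_i$.

**Proposition 1.** *We have $\Lambda^{\mathrm{aff}}/t=k[x]/J$. For $j\ge\rho-1$, we have $t^n\Lambda\subset L_j$, and the projection $L_j\to\Lambda^{\mathrm{aff}}$ is onto.*

*Proof.* By Lemma 4, $F_1,\dots,F_n,t$ is a regular sequence at each point of $V(J)$. So $V(F)$ has no torsion there and coincides with $Z$. This gives the first claim. The inclusion follows from Theorem 3 (B), since completion is exact.

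For the last claim, restrict $K$ to $t=0$. Its cohomology is supported on two disjoint closed sets: the finite set $V(J)$, and a subset of $\{x_0=0\}$. Near $V(J)$ it resolves $k[x]/J$, which is therefore a direct summand of it in the derived category. As in Step 1, its $\mathbb H^0$ in degree $j$ is a quotient of $P_j$. So $P_j\to k[x]/J$ is onto, and Nakayama's lemma concludes. ∎

The last argument is a classical interpolation bound (see [7]). Taking $e=0$ over $\bar k$, we obtain:

$$\dim_kA\le d^n,\quad\text{and } A \text{ is spanned by the polynomials of degree at most }\rho-1. \tag{2}$$

## 4. Discarding the zeros at infinity

**Overview of Algorithm 1.** A high power of $u_0$ kills $\Lambda^\infty$ to high precision and is invertible on $\Lambda^{\mathrm{aff}}$. The powers of $u_0$ need not preserve $L_{\rho+1}$. By Proposition 1, however, all the operators $t^nu_0^m$ do, with the same factor $t^n$. Each squaring therefore loses only $n$ digits. Set
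$$a=\lceil\log_2((n+1)\Delta)\rceil,\qquad M=n(a+2)+1=O(n^2\log d).$$

> **Algorithm 1: AffinePart**
>
> *Input:* the $\Gamma$-modules $L=\bar R_\rho/t^M$ and $L'=\bar R_{\rho+1}/t^M$, with the action of $t$, and the maps $\xi_i,\xi_\ell:L\to L'$ of multiplication by $x_i$ and by $\ell$.
>
> *Output:* $B=k[x]/J$ with its multiplication operators, and the map $\varphi:L'\to B$ that sets $t=0$, $x_0=1$.
>
> 1. For each generator $v$ of $L'$, find $v'\in L$ with $\xi_\ell(v')=t^nv$, and set $W(v)=\xi_0(v')$. Lower the precision of $L'$ by $n$.
> 2. Repeat $a$ times. For each generator $v$, find $w$ with $t^nw=W(W(v))$. Replace $W$ by the map $v\mapsto w$, and lower the precision by $n$.
> 3. The precision is now $n+1$. Set $B=W(L')/tW(L')$, and let $\varphi(v)$ be the class of $W(v)$.
> 4. For each generator $b$ of $B$, find $v\in L$ with $\varphi(\xi_0v)=b$. Set $x_i\cdot b=\varphi(\xi_iv)$ for $i>e$.

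**Proposition 2 (Correctness of Algorithm 1).** *The output satisfies its specification. The algorithm uses $O(n\log d)$ basic operations.*

*Proof.* Write $L'_*=L_{\rho+1}\subset\Lambda$, so that $L'$ is a truncation of $L'_*$.

*Line 1.* The element $v'$ exists because $t^n\Lambda\subset L_\rho$. It differs from $t^nv$ by an element of $t^M\Lambda$. Hence $\xi_0(v')-t^nu_0v$ lies in $t^M\Lambda\subset t^{M-n}L'_*$. So $W=t^nu_0$ at the new precision.

*Line 2.* Suppose $W=t^nu_0^m$ modulo $t^{M'}$. The equation has the solution $w=t^nu_0^{2m}v\in L'_*$. Since $L'_*$ has no torsion, this solution is unique modulo $t^{M'-n}$. After the loop, $W=t^n\theta$ modulo $t^{n+1}$, where $\theta=u_0^{2^a}$.

*Line 3.* We have $u_0^\Delta\Lambda^\infty\subset t\Lambda^\infty$. Therefore
$$t^n\theta\Lambda^\infty\subset t^{2n+1}\Lambda\subset t^{n+1}L'_*.$$
So $W(v)\equiv t^n\theta v^{\mathrm{aff}}$ modulo $t^{n+1}L'_*$, where $v^{\mathrm{aff}}$ is the first component of $v$.

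Now $\theta$ is a unit of $\Lambda^{\mathrm{aff}}$, and $L'_*\to\Lambda^{\mathrm{aff}}$ is onto. Thus $\varphi(v)=0$ if and only if
$$t^n\theta v^{\mathrm{aff}}\in t^{n+1}\Lambda^{\mathrm{aff}}+t^{n+1}L'_*.$$
Projecting to $\Lambda^{\mathrm{aff}}$ shows that this is equivalent to $v^{\mathrm{aff}}\in t\Lambda^{\mathrm{aff}}$. For a form of degree $\rho+1$, it means that its value at $t=0$, $x_0=1$ lies in $J$. Hence $\varphi$ identifies $B$ with $k[x]/J$ as specified.

*Line 4.* The element $v$ exists because $P_\rho\to k[x]/J$ is onto. Under the identification, $\varphi(\xi_iv)=x_i\varphi(\xi_0v)$.

Each pass of Line 2, and each variable in Line 4, takes a bounded number of basic operations. ∎

Since $J\subset I$, the algebra $A$ is the quotient of $B$ by the elements $\varphi(x_0^{\rho+1-d}f_j^h)$. Lemma 2 computes it. It remains to produce the input of Algorithm 1, and to read off the Gröbner basis.

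## 5. Any number of variables

Here $e=0$. The Macaulay matrix of degree $\rho$ can be exponentially larger than $d^n$. We avoid it by raising the degree one step at a time, removing the torsion at each step. For $j\ge d$ put
$$Q_{j+1}=\operatorname{coker}\big(\bar R_{j-1}\otimes\Lambda^2P_1\to\bar R_j\otimes P_1\big),$$
where $\Lambda^2$ denotes the exterior square, and $v\otimes(x_i\wedge x_l)$ maps to $x_iv\otimes x_l-x_lv\otimes x_i$.

**Lemma 5.** *We have $\bar Q_{j+1}=\bar R_{j+1}$, and $t^n$ kills the torsion of $Q_{j+1}$.*

*Proof.* The same cokernel formed with $P_{j-1}$ and $P_j$ is $P_{j+1}$. Hence $Q_{j+1}=P_{j+1}[t]/P_1G_j$, where $G_j$ is the kernel of $P_j[t]\to\bar R_j$. For $j\ge d$ we have
$$\langle F\rangle_{j+1}\subset P_1G_j\subset G_{j+1}.$$
So $Q_{j+1}$ is the quotient of $R_{j+1}$ by part of its torsion. Theorem 3 (A) concludes. ∎

> **Algorithm 2: DegreeByDegree**
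>
> *Input:* $f_1,\dots,f_s$ and a monomial order. *Output:* the reduced Gröbner basis of $I$.
>
> 1. Choose $F_1,\dots,F_n$ and $\ell$. Set $M'=M+n(\rho-d+1)$.
> 2. Compute $\bar R_{d-1}=P_{d-1}[t]$ and, by Lemma 3, $\bar R_d$, both modulo $t^{M'}$.
> 3. For $j=d,\dots,\rho$: compute $Q_{j+1}/t^{M'}$. Deduce $\bar R_{j+1}/t^{M'-n}$ by Lemma 3, with the multiplications $\bar R_j\to\bar R_{j+1}$. Lower $M'$ by $n$.
> 4. Compute $B$ by Algorithm 1, then $A$ by Lemma 2.
> 5. Apply Fact 2 to the element $1\in A$.

**Proof of Theorem 1.** Line 3 is correct by Lemmas 3 and 5, because cokernels commute with reduction modulo $t^{M'}$. It ends at precision $M$. Line 4 is correct by Proposition 2. The classes of $1$ and of the $f_j$ are carried from degree $d$ to degree $\rho+1$ by the multiplications by $x_0$.

Over $k(t)$, the $F_i$ define a zero-dimensional complete intersection in $\mathbb P^n$. Its Hilbert function is at most $d^n$, so every $\bar R_j$ has rank at most $d^n$. All the vector spaces involved thus have dimension at most $r=(nd)^{O(1)}d^n$. The algorithm performs $(nd)^{O(1)}+O(s/r)$ basic operations, which gives the stated cost.

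It can fail only if (G) fails or if $\ell$ vanishes at a point of $Z_0$. ∎

**Corollary 1.** *If $k$ contains the set $S$, the Gröbner bases of all primary components of $I$ can be computed within the bound of Theorem 1, plus the factorization of one univariate polynomial of degree at most $d^n$.*

*Proof.* A random linear form $u$ separates the points of $V(I)$ with probability at least $1-d^{2n}/|S|$. Compute its characteristic polynomial on $A$ [17], and factor it as $\prod p_i^{m_i}$. The primary components are then the ideals $I+\langle p_i(u)^{m_i}\rangle$.

Split the factors into two groups of nearly equal cardinality, with products $\chi_1$ and $\chi_2$. Evaluate $\chi_1(u)$ and $\chi_2(u)$ in $A$ by doubling, form the two quotients by Lemma 2, and recurse. There are $O(n\log d)$ levels, and the dimensions on each level add up to at most $d^n$. Apply Fact 2 at the leaves. ∎

## 6. A fixed number of variables

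Now $n$ is fixed and $e=1$. The modules have size $r=\tilde O(d^{n-1})$, so a basic operation costs $\tilde O(d^{\omega(n-1)+1})$.

### 6.1 Presentations from Macaulay matrices

**Proposition 3.** *The algebra $A$ can be computed as a $k[x_1]$-module of size $r$ in $\tilde O(1+s/d^{n-1})$ basic operations. The output includes its multiplication operators, and the classes of all monomials in $x_2,\dots,x_n$ of degree at most $\rho$.*

*Proof.* Let $j$ be $\rho$ or $\rho+1$, and put $T=R_j/t^{M+n}$. As a $k[x_1]$-module, $T$ is generated by the $t^b\mu$, with $b<M+n$ and $\mu$ a monomial of $P_j$. Its relations are the rows of a Macaulay matrix $\mathcal M$ with $O(r)$ rows and columns and with entries of degree at most $d$. By Theorem 3 (A) and Lemma 3, the module we need is $t^nT$. It has finite dimension over $k$, although $T$ may not.

Evaluate $\mathcal M$ at a random value of $x_1$. Its rank drops with probability $O(rd/|S|)$. Choose rows of the evaluated matrix that form a basis of its row space, and complete them with unit vectors to an invertible matrix.

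If the rank did not drop, these unit vectors generate a free $k[x_1]$-submodule $T_1$ of $T$. A free module has no nonzero submodule of finite dimension over $k$, so $t^nT$ embeds in $T/T_1$.

The module $T/T_1$ is presented by a nonsingular matrix of degree at most $d$, together with the remaining rows of $\mathcal M$. Fact 1 and Lemma 1 give its Hermite basis. The relations among the $t^{n+b}\mu$ in $T/T_1$, for $b<M$, then present $\bar R_j/t^M$ on the generators $t^b\mu$.

Multiplication by $t$ or by a projective variable sends a generator to a generator or to zero, so the input of Algorithm 1 is known. The $x_0^{\rho+1-d}f_j^h$ are vectors of degree at most $d$, which we reduce by Lemma 1 (a). Proposition 2 and Lemma 2 finish the proof. ∎

### 6.2 Deducing the Gröbner basis

**Proof of Theorem 2.** We start from the output of Proposition 3. By squaring, we compute the operators $x_i^{2^b}$ for all $i$ and for $b=O(\log d)$. The classes of any $r$ monomials of degree $d^{O(1)}$ can then be obtained in $\tilde O(1)$ basic operations.

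*Graded orders.* By (2), standard monomials have degree at most $\rho-1$, so the reduced basis has degree at most $\rho$. Let $\mathcal N$ be the free $k[x_1]$-module on the monomials $\mu$ in $x_2,\dots,x_n$ of degree at most $\rho$. Lemma 1 (b) gives the Hermite basis of $I\cap\mathcal N$.

On $\mathcal N$, the monomial order compares terms $x_1^b\mu$ first by $b+\deg\mu$. It breaks ties by a fixed ordering of the $\mu$, independent of the degree. So the reduced Gröbner basis of the module $I\cap\mathcal N$ is a shifted Popov form, which Fact 1 computes.

Since $\mathcal N$ contains all standard monomials, each row of this form is a monomial minus its normal form. The rows whose leading monomials are minimal for divisibility form the reduced basis of $I$. This proves statement 1.

*The lexicographic order.* Let $\mu$ be a monomial in $x_2,\dots,x_n$, and let $A_{\prec\mu}$ be the $k[x_1]$-submodule of $A$ spanned by the smaller ones. Let $h_\mu$ be the monic generator of the ideal $\{h\in k[x_1]:h\mu\in A_{\prec\mu}\}$. Then $x_1^b\mu$ is standard exactly when $b<\deg h_\mu$. Moreover $h_\mu$ divides $h_\nu$ whenever $\nu$ divides $\mu$.

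Let $\kappa$ bound the number of divisors of every standard monomial in $x_2,\dots,x_n$. The following values are valid.

- We can always take $\kappa=d^n$, by (2).
- If $n=2$ we can take $\kappa=d$. Indeed, each fibre $A\otimes\bar k/(x_1-c)$ has dimension at most $d$. So $A$ has at most $d$ generators over $k[x_1]$, and $x_2$ satisfies a monic relation of degree $d$ by Cayley–Hamilton.
- If $h_1$, the generator of $I\cap k[x_1]$, is separable, we can take $\kappa=d^{n-1}$. Indeed, $x_1$ is then diagonalizable over $\bar k$. Let $\mu$ be standard and let $c$ be a root of $h_\mu$. Each divisor of $\mu$ contributes one dimension to $A\otimes\bar k/(x_1-c)$, which has dimension at most $d^{n-1}$ by Bézout's theorem.

List in increasing order the $\tilde O(\kappa)$ monomials in $x_2,\dots,x_n$ that have at most $2\kappa$ divisors. They include every such monomial that occurs in the reduced basis. Cut the list into blocks of length $r$, and let $A_i$ be the submodule spanned by the first $i$ blocks.

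For increasing $i$, compute the Hermite basis of the relations of block $i$ in $A/A_{i-1}$. Its diagonal entries are the $h_\mu$, because $A_{\prec\mu}$ is spanned by standard monomials. This determines the leading monomials of the reduced basis.

There are $\tilde O(d^{n-1})$ of them. Indeed, such a monomial $x^\alpha$ satisfies $\prod(\alpha_i+1)\le2d^n$. Omitting its largest exponent leaves a product at most $2d^{n-1}$. By minimality, the omitted exponent is determined by its position and by the other exponents.

It remains to find their normal forms. Compute their classes in $A$, and go through the blocks in decreasing order. At block $i$ the current elements lie in $A_i$. By Lemma 1 (c), write them modulo $A_{i-1}$ as sums $\sum p_\mu\mu$ over that block, with $\deg p_\mu<\deg h_\mu$. Subtract these sums. At the end, each leading monomial has been expressed in standard monomials.

Each block takes $\tilde O(1)$ basic operations, and there are $\tilde O(1+\kappa/d^{n-1})$ blocks. This proves statements 2 and 3.

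*Any order.* The Hermite basis of $A$ provides a $k$-basis of at most $d^n$ elements. Applying the $n$ operators to it takes $\tilde O(d)$ basic operations, and yields the multiplication matrices over $k$. Since $\omega(n-1)+2\le\omega n$, Fact 2 proves statement 4.

Besides the two failures of Theorem 1, the only possible failure is a drop of rank in Proposition 3. ∎

## 7. Elements of optimality

**Proposition 4.** *Fix $n\ge2$ and a monomial order, and put $N=\lfloor\frac13\binom{n+d-2}{n-1}\rfloor=\Theta(d^{n-1})$. The product of two $N\times N$ matrices can be read off the reduced Gröbner basis of a zero-dimensional ideal with $O(d^{n-1})$ generators of degree at most $d$.*

*Proof.* Arrange $3N$ monomials of degree $d-1$, in decreasing order, into three column vectors $u,v,w$. Given matrices $G$ and $H$, take the ideal generated by the entries of $u-Gv$, the entries of $v-Hw$, and all monomials of degree $d$. Its reduced basis contains the entries of $u-GHw$. ∎

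So an algorithm with cost $O(d^\tau)$ multiplies matrices with exponent $\tau/(n-1)$. When $\omega$ is taken close to the true exponent, statements 1 and 2 of Theorem 2 are optimal up to a factor of about $d$. If that exponent is $2$, they essentially match the size $d^{2n-1}$ of the input.

## 8. Concluding remarks

**The lexicographic order.** We do not know whether the extra factor $d$ in statement 3 of Theorem 2 is needed. It comes from non-radical ideals in three or more variables that have many standard monomials free of $x_1$. In two variables this does not happen, and every zero-dimensional ideal is handled in $\tilde O(d^{\omega+1})$ operations. Neither the modulus nor the non-nilpotency hypothesis of [8] is required.

**Randomization.** The algorithms are of Monte Carlo type, and they assume that $I$ is zero-dimensional. A deterministic version would require, in particular, an explicit deformation satisfying (G).

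**Other measures.** The bounds count field operations, and they are stated in terms of the Bézout number. Versions for unbalanced degrees, for mixed volumes and for bit complexity over $\mathbb Q$ are not proved here. The algorithms have not been implemented, and no claim is made about how they compare in practice with F4 [12].
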